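\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem_main}{Main Theorem}
\newtheorem*{theorem_nonum}{Theorem}
\newtheorem*{result_main}{Main Result}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\rate}{rate}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\score}{score}
\DeclareMathOperator{\deficit}{deficit}

\title{Truthful Couples Cannot Beat the Grand Bundle:\\ Settling Two-Player XOS Auctions}
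\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the best welfare guarantee of a truthful, communication-efficient auction of $m$ items to two fractionally subadditive (XOS) bidders. Without incentives the answer is known to be $3/4$, and selling all items as one bundle truthfully guarantees $1/2$. \emph{We show that this trivial auction is optimal}: for every constant $\eps>0$, a truthful $(1/2+\eps)$-approximation requires communication $\exp(\Omega(\sqrt m))$. The best earlier hardness was $3/4-1/240$. Our bound also covers mechanisms that are only truthful in expectation, and valuations that are arbitrarily close to additive.

For truthfulness in expectation we also find the lower-order term. The optimal guarantee with polynomial communication is $\frac12+\Theta\big(\frac{\log\log m}{\log m}\big)$.

Unlike the earlier bound, ours does not pass through simultaneous protocols. We show that beating $1/2$ forces a bidder's utility to rise steadily along a long sequence of bounded valuations, which is impossible.
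\end{abstract}

\section{Introduction}

\textbf{Background.} In a combinatorial auction, a set $M$ of $m$ items is divided among bidders with private valuations $v_i:2^M\to\mathbb{R}_+$, with the aim of maximizing the welfare $\sum_i v_i(S_i)$. A valuation is too large to transmit, and its owner may lie about it. The VCG mechanism handles the second difficulty and approximation algorithms handle the first. A founding question of algorithmic mechanism design is how much is lost by handling both at once.

\paragraph{State of the art.} For two bidders, a second-price auction for the grand bundle $M$ is truthful and guarantees half of the optimal welfare. Ezra, Feldman, Neyman, Talgam-Cohen and Weinberg~\cite{EFNTW19} proved that for subadditive bidders no protocol with polynomial communication does better by a constant, truthful or not. So incentives cost nothing there. For XOS bidders there is room for a loss, since non-truthful protocols achieve $3/4$~\cite{DS06,Fei09}, which is optimal~\cite{DNS10}.

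\paragraph{The case of two XOS bidders.} Dobzinski~\cite{Dob16} proposed this case as the place to separate truthful mechanisms from protocols, and reduced the task to a lower bound for simultaneous protocols. Assadi, Khandeparkar, Saxena and Weinberg~\cite{AKSW20} carried out this plan and showed that deterministic truthful mechanisms cannot beat $3/4-1/240$. Their bound extends to universally truthful mechanisms that reach this ratio with probability noticeably above $1/2$. This left open whether truthfulness costs a sliver of the algorithmic advantage or all of it. It also left open whether there is any cost when welfare or incentives are measured in expectation. We answer both questions.

\begin{result_main}[Informal]
For two XOS bidders, no truthful mechanism with polynomial communication beats the grand-bundle auction by a constant. This holds for deterministic, universally truthful, and truthful-in-expectation mechanisms.
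\end{result_main}

\paragraph{Implications.}
(1) Qiu~\cite{Qiu26} recently gave a universally truthful $0.618$-approximation for two submodular bidders. So, in the hierarchy submodular $\subset$ XOS $\subset$ subadditive, non-trivial truthful two-bidder auctions exist for the first class and for no other.

(2) Adding bidders with zero valuations extends our bound to any number $n\ge2$ of bidders, where protocols achieve $1-(1-1/n)^n>1-1/e$~\cite{Fei09}. Hence truthful-in-expectation mechanisms are strictly weaker than protocols for every $n\geq 2$. We know of no earlier published communication separation for this solution concept in combinatorial auctions.

(3) Every valuation $v$ in our proof satisfies $w(S)\le v(S)\le w(S)+2\eps\, w(M)$ for some additive $w$. On this class, a simultaneous protocol achieves $1-4\eps$: each bidder sends $w$, and each item goes to the higher weight. Truthfulness therefore costs a factor approaching $2$, the largest possible with two bidders, on instances that are nearly trivial without incentives.

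\subsection{Main Result and Intuition}

\begin{theorem_main}
Consider truthful-in-expectation mechanisms for two XOS bidders. For every constant $\eps>0$, a $(1/2+\eps)$-approximation requires communication $\exp(\Omega(\sqrt m))$. Moreover, there is a constant $C$ such that, for large $m$, a $\big(\frac12+C\frac{\log\log m}{\log m}\big)$-approximation requires communication $\exp(m^{1/3})$.
\end{theorem_main}

The construction starts from an additive skeleton. The items form a chain of classes $B_1,A_1,B_2,A_2,\dots$ of rapidly decreasing size. Alice should receive the classes $A_t$ and Bob the classes $B_t$. Bob also has a little value for $A_t$, and he cannot tell its items from those of $B_t$. Likewise, Alice cannot tell $B_{t+1}$ from $A_t$. An outcome that beats $1/2$ must have two features. First, Bob's bundle reveals where the classes $A_t$ are, because it favors $B_t$ over $A_t$. Second, somewhere in the chain, Alice's fraction of $A_t$ and Bob's fraction of $B_{t+1}$ sum to more than one.

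Next we give Bob faint extra tastes. For each guess of the location of the classes $A_t$ he has some sparse random sets, called \emph{markers}. He enjoys receiving a marker when his bundle supports the corresponding guess. Bob can cheaply obtain any sparse part of $A_t$ by claiming that it belongs to $B_{t+1}$, since Alice's valuation cannot contradict him. So either he already receives much of a marker whose guess is correlated with the truth, or more markers would raise his utility.

In the first case, the second feature forces Alice's bundle to have a hole where that marker lies. We give Alice faint extra tastes as well. She has sparse random sets, called \emph{probes}, and she enjoys bundles with a hole at a probe. By slightly misreporting the location of her classes, she can steer Bob among exponentially many unrelated groups of markers. If one group matched her probes, she would gain by steering him to it. Detecting such a match is as hard as \textsc{Disjointness}, so the mechanism must grant her this gain even when there is no match. Thus more probes would raise her utility.

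Either way, enriching one of the valuations raises its owner's utility by a fixed amount. The valuations stay bounded however many markers and probes we add, because one bundle cannot correlate with many nearly orthogonal sets. This is the contradiction.

\subsection{Extensions}

The lower bound survives two further relaxations (Theorem~\ref{thm:lower}). The mechanism may be only approximately truthful, and it may reach the ratio $1/2+\eps$ with only a small constant probability. We also show that the lower-order term in the Main Theorem is the right one.

\begin{theorem_nonum}
There is a truthful-in-expectation mechanism for two XOS bidders that uses $\poly(m)$ communication and guarantees a $\big(\frac12+\Omega(\frac{\log\log m}{\log m})\big)$-approximation.
\end{theorem_nonum}

\subsection{Related Work}

\paragraph{Communication complexity of combinatorial auctions.} The table lists the guarantees for two bidders and polynomial communication, ignoring lower-order terms.

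\begin{center}
\begin{tabular}{||l||c|c|c||}
\hline
$n=2$ & Submodular & XOS & Subadditive\\ \hline
Protocol & $\frac{13}{17}$~\cite{FV10} & $\frac34$~\cite{DS06,Fei09} & $\frac12$\\ \hline
Hardness for protocols & $\frac{17}{18}$~\cite{DV13} & $\frac34$~\cite{DNS10} & $\frac12$~\cite{EFNTW19}\\ \hline
Truthful mechanism & $0.618$~\cite{Qiu26} & $\frac12$ & $\frac12$\\ \hline
Earlier truthful hardness & $\frac{17}{18}$~\cite{DV13} & $\frac34-\frac1{240}$~\cite{AKSW20} & $\frac12$~\cite{EFNTW19}\\ \hline
This paper & & $\mathbf{\frac12}$ & \\ \hline
\end{tabular}
\end{center}

The communication bound of~\cite{AKSW20} is $\exp(\Omega(m))$, which is larger than ours. Their instances are binary XOS, a class on which simultaneous protocols achieve $3/4$ in expectation~\cite{BMW18}. Ron, Thomas, Weinberg and Zhang~\cite{RTWZ24} separate deterministic mechanisms from protocols for three bidders who may be subadditive or single-minded. Qiu~\cite{Qiu26} proves strong lower bounds under the more demanding requirement of dominant strategies. For many XOS bidders, Rubinstein and Singla~\cite{RS26} give a universally truthful $O(\log\log m)$-approximation.

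\paragraph{Related techniques.} That a truthful mechanism must honor a well-hidden best option is the basis of Dobzinski's lower bounds~\cite{Dob11,Dob16}. Dughmi and Vondr\'ak~\cite{DV11} introduced the method of amplifying a bidder's gain over many levels until it becomes impossible. They used it against truthful-in-expectation mechanisms with value queries, and~\cite{DV12} gave a computational version. Our argument follows this outline. In the communication model the mechanism can read any short secret, and the new ingredients are the markers, the probes, and the steering that links them. Estimating utilities by sampling the envelope formula goes back to~\cite{APTT03}. Our mechanism uses exponentially growing prices as in~\cite{BGN03,KV12}, and its analysis splits value into utility and revenue as in~\cite{FGL15}.

\subsection{Summary}

For two XOS bidders, the optimal truthful guarantee is $1/2+o(1)$ under all three standard notions of truthfulness. For truthfulness in expectation it is $\frac12+\Theta(\frac{\log\log m}{\log m})$. We leave open the lower-order term for the two stronger notions, and the optimal constant for submodular bidders.

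\section{Preliminaries}\label{sec:prelim}

A valuation is \emph{XOS} if it is a maximum of additive functions with nonnegative weights. Alice has valuation $a$, Bob has valuation $b$, and $\opt=\max_S a(S)+b(M\setminus S)$. A \emph{mechanism} is a randomized protocol that outputs disjoint bundles $S_A,S_B$ and payments with finite expectations. Its communication is the maximum, over inputs, of the expected number of bits sent. It is an \emph{$\alpha$-approximation} if $\E[a(S_A)+b(S_B)]\ge\alpha\cdot\opt$ on every input. As usual, a single value can be sent with $\poly(m)$ bits; all values in our lower bound are rationals of this length.

\begin{definition}
A mechanism is \emph{$\xi$-truthful} if, whatever the other bidder's valuation, a bidder with valuation $v$ gains at most $\xi\cdot v(M)$ in expected utility (value minus payment) by acting as if her valuation were another XOS function. It is \emph{truthful in expectation} if this holds with $\xi=0$.
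\end{definition}

Deterministic truthful and universally truthful mechanisms are truthful in expectation. We assume nothing about individual rationality or the signs of payments.

Let $u_A(a,b)$ be Alice's expected utility on input $(a,b)$ minus her expected utility on input $(0,b)$. Define $u_B(a,b)$ symmetrically. If the mechanism is $\xi$-truthful and $a(M)\le 2$, then for every XOS valuation $a'$,
\begin{equation}\label{eq:ic}
u_A(a,b)\ \ge\ u_A(a',b)+\E\big[a(S_A)-a'(S_A)\big]-2\xi,
\end{equation}
where $S_A$ is her bundle on input $(a',b)$. The same holds for Bob.

The following two lemmas are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:sample}
Let $a(M)\le2$, and run a $\xi$-truthful mechanism on $(\frac jK a,b)$ with $j$ uniform in $\{1,\dots,K\}$. Then $|u_A(a,b)-\E[a(S_A)]|\le 2/K+2K\xi$. The same holds for Bob.
\end{lemma}

\begin{lemma}\label{lem:xos}
Let $v$ be monotone with $v(\emptyset)=0$. Suppose that for every nonempty $S$ there is a nonnegative measure $\mu$ on $S$ with $\mu(S)\le v(S)$, such that $v(T)\ge v(S)-\mu(S\setminus T)$ for all nonempty $T\subseteq S$. Then $v$ is XOS.
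\end{lemma}

We use the inequalities of Hoeffding (with and without replacement) and McDiarmid, and one communication lower bound.

\begin{theorem}[\cite{KS92,Raz92}]\label{thm:disj}
Alice and Bob hold subsets of $[N]$ that share at most one element. Any public-coin protocol that decides whether the sets are disjoint, with error at most $1/3$ on every such input, uses $\Omega(N)$ bits.
\end{theorem}

We write $\rate(S,T)=|S\cap T|/|T|$, with $\rate(S,\emptyset)=0$, and $\phi(x)=\min\{1,\max\{0,x\}\}$.

\section{Main Construction}\label{sec:construction}

Let $R$ be an integer larger than a suitable absolute constant, let $\eps=1/R$, and let $d$ be a positive multiple of $R^{60}$. Set
\[
s=R^{100}d,\qquad \rho=\eps^{16},\qquad L=R^{41}.
\]
A \emph{random set} contains each item independently with probability $\rho$. We have not optimized any exponent.

\subsection{The Additive Skeleton}

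Let $s_t=sR^{2(R+1-t)}$. The items are partitioned into classes $A_1,\dots,A_R$ and $B_1,\dots,B_{R+1}$, with $|A_t|=\eps d s_t$ and $|B_t|=(1-\eps)ds_t$. There are at most $2d^2R^{100+2R}$ items in all.

\begin{itemize}[itemsep=1pt]
\item For $t\le R$, split $A_t$ and $B_t$ into sets of size $s_t$. These $d$ sets are \emph{Bob's cells of zone $t$}. The $\eps d$ cells inside $A_t$ are \emph{contested}. Let $\cQ$ be the collection of all $Rd$ of Bob's cells.
\item For $t\le R$, split $B_{t+1}$ into $\eps d$ equal \emph{shares}, and attach one share $D$ to each contested cell $c\subseteq A_t$. The sets $P=c\cup D$ are \emph{Alice's cells of zone $t$}. Let $\cP$ be the collection of all $d$ of Alice's cells. Note that $|D|=\eps(1-\eps)|c|\geq s$.
\end{itemize}

A random \emph{layout} $(\cQ,\cP)$ is obtained by applying a uniformly random permutation of the items to one fixed such arrangement. The collections are unordered, and the zone of a cell is determined by its size. The pair $(\cQ,\cP)$ determines the contested cells and the shares. Bob's valuation will depend on $\cQ$ but not on $\cP$, and Alice's on $\cP$ but not on $\cQ$. Their additive parts are the probability measures
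\[
w_A(S)=\frac1d\sum_{P\in\cP}\rate(S,P),\qquad w_B(S)=\frac1{Rd}\sum_{c\in\cQ}\rate(S,c).
\]

A \emph{pattern} is a set $X\subseteq\cQ$ with exactly $\eps d$ cells in each zone. The contested cells form the \emph{true pattern} $X^*$. For patterns $X,Y$ and a bundle $S$, define the overlap and the gap by
\[
\ov(X,Y)=\frac{|X\cap Y|}{Rd}-\eps^2,\qquad \gap_X(S)=w_B(S)-\frac1d\sum_{c\in X}\rate(S,c).
\]
A positive gap means that $S$ contains less of the cells in $X$ than of an average cell. Adding or removing an item $e$ changes $\gap_X$ by at most $w_B(e)/\eps$.

\subsection{Bob's Valuation}

At \emph{level $k$}, Bob has $k$ independent random sets for each pattern, called its \emph{markers}. For a marker $F$ of pattern $X$, a cell $c\in\cQ$, and a threshold $\tau\in\{0,\eps,\dots,1-\eps\}$, let
\[
\score_{c,\tau}(F,S)=\phi\Big(\frac{\gap_X(S)}{\eps}-1\Big)\cdot\phi\Big(\frac{\rate(S,F\cap c)-\tau}{\eps}+1\Big).
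\]
The score is $1$ if the gap is at least $2\eps$ and the rate is at least $\tau$. It is positive only if the gap exceeds $\eps$ and the rate exceeds $\tau-\eps$.

A family of markers is \emph{spread} if the patterns of any two members have overlap at most $\eps^5$. Let $h_{c,\tau}(S)$ be the largest total score of a spread family. Let $\cF_{c,\tau}(S)$ be a family attaining it in which every score is positive, chosen by a fixed rule. Let $h$ be the average of $h_{c,\tau}$ over all $R^2d$ pairs $(c,\tau)$. Bob's valuation is
\[
b(S)=w_B(S)+\eps^{8}h(S)+\eps\cdot\one[S\ne\emptyset].
\]

\begin{lemma}\label{lem:bob}
For every choice of markers, $b$ is XOS and $w_B\le b\le w_B+2\eps$. Moreover, for every $S$ there is a nonnegative measure $\mu^S$ on $M$, of total mass at most $2\eps^{-6}$, such that for every $T$,
\begin{equation}\label{eq:lip}
\frac1{R^2d}\sum_{c,\tau}\ \sum_{F\in\cF_{c,\tau}(S)}\score_{c,\tau}(F,T)\ \ge\ h(S)-\mu^S(S\triangle T).
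\end{equation}
\end{lemma}

\begin{proof}
We first show that $r=|\cF_{c,\tau}(S)|$ is at most $\eps^{-4}$. Use the inner product on $\mathbb{R}^{\cQ}$ that averages over cells. Put $\tilde X=\one_X-\eps$ and $z_c=\rate(S,c)$. Then $\langle\tilde X,\tilde Y\rangle=\ov(X,Y)$, $\|\tilde X\|^2\le\eps$, $\|z\|\le1$ and $\langle z,\tilde X\rangle=-\eps\gap_X(S)$. Summing over the patterns of the family and applying Cauchy--Schwarz gives
\[
r^2\eps^4\le\Big\|\sum\tilde X\Big\|^2\le r\eps+r^2\eps^5 .
\]
So $r\le 2\eps^{-3}\le\eps^{-4}$, and in particular $b\le w_B+2\eps$.

Adding or removing an item $e$ changes $\score_{c,\tau}(F,\cdot)$ by at most $w_B(e)/\eps^2$, plus $1/(\eps|F\cap c|)$ if $e\in F\cap c$. These bounds form a measure of mass at most $2\eps^{-2}$. Sum these measures over $\cF_{c,\tau}(S)$ and average over $(c,\tau)$. The result is a measure $\mu^S$ satisfying~\eqref{eq:lip}.

Adding $e$ never lowers the second factor of a score. So it lowers $\eps^8h$ by at most $\eps^8\cdot\eps^{-4}\cdot w_B(e)/\eps^2\le w_B(e)$, and $b$ is monotone. Finally, $h(T)$ is at least the left side of~\eqref{eq:lip}. Lemma~\ref{lem:xos} therefore applies with $\mu=w_B+\eps^8\mu^S$ restricted to $S$, because $\mu(S)\le w_B(S)+\eps\le b(S)$.
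\end{proof}

\subsection{Alice's Valuation}

At \emph{level $\ell$}, Alice has $\ell$ batches of $L2^{Rd}$ independent random sets each, called \emph{probes}. For a probe $G$ and a cell $P\in\cP$, let
\[
\deficit_P(G,S)=\frac{|S\cap P|}{|P|}-\frac{|S\cap G\cap P|}{\rho|P|}.
\]
Let $g_P(S)$ be the sum of the $\eps^{-19}$ largest values of $\phi(\deficit_P(G,S)/\eps-1)$ over all probes $G$. Let $g$ be the average of $g_P$ over $P\in\cP$. Alice's valuation is
\[
a(S)=w_A(S)+\eps^{37}g(S)+\eps\cdot\one[S\ne\emptyset].
\]

\begin{lemma}\label{lem:alice}
For every choice of probes, $a$ is XOS and $w_A\le a\le w_A+2\eps$. For nonempty $S$ and $T$, we have $|a(S)-a(T)|\le(1+\eps)\,w_A(S\triangle T)$.
\end{lemma}

\begin{proof}
Adding or removing $e\in P$ changes each deficit in $P$ by at most $1/(\rho|P|)$. So it changes $\eps^{37}g$ by at most $\eps^{37}\eps^{-19}/(\eps\rho\, d|P|)=\eps\, w_A(e)$. This gives monotonicity and the last claim. Lemma~\ref{lem:xos} applies with $\mu=(1+\eps)w_A$, and $\eps^{37}g\le\eps^{18}$ gives the upper bound.
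\end{proof}

Let $\cD_{\ell,k}$ be the distribution of $(a,b)$ when the layout, the probes of level $\ell$, and the markers of level $k$ are drawn independently. We regard a sample as including this underlying data. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:regular}
For $\ell,k\le L$, with probability at least $1-e^{-d}$ a sample from $\cD_{\ell,k}$ is \emph{regular}, meaning that:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $|F\cap T|\le(1+\eps)\rho|T|$ for every marker $F$ and every contested cell or share $T$;
\item for every $P\in\cP$ and every $S$, fewer than $\eps^{-19}$ probes $G$ have $\deficit_P(G,S)>\eps$.
\end{enumerate}
\end{lemma}

\section{Truthful Mechanisms for XOS Valuations}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Let $\eps=1/R$ for a sufficiently large integer $R$, let $d$ be a positive multiple of $R^{60}$, and let $m\ge 2d^2R^{100+2R}$. Suppose that an $\eps^{100}$-truthful mechanism for two XOS bidders obtains, on every input, welfare at least $(1/2+9\eps)\opt$ with probability at least $\eps$. Then its communication is at least $\exp(\eps^{53}d)$.
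\end{theorem}

Fix such a mechanism, and put $\xi=\eps^{100}$. Surplus items can be made worthless, so we assume that $M$ is the item set of Section~\ref{sec:construction}. Write $\bar u_A(\ell,k)$ and $\bar u_B(\ell,k)$ for the expectations of $u_A$ and $u_B$ under $\cD_{\ell,k}$. Our valuations are bounded by $2$. By Lemma~\ref{lem:sample} with $K=R^{50}$, all these expectations lie in $[-4\eps^{50},\,2+4\eps^{50}]$.

\subsection{Good Outcomes Contain Conflicts}

Consider the following experiment. Draw $(a,b)$ from $\cD_{\ell,k}$, run the mechanism to get $(S_A,S_B)$, and pick one of Alice's cells $P=c\cup D$ uniformly at random. Let
\[
x_P=\rate(S_A,c),\qquad y_P=\rate(S_B,D).
\]

\begin{definition}
There is a \emph{conflict} at $P$ if $\gap_{X^*}(S_B)\ge3\eps$ and $x_P+y_P\ge1+7\eps$. In that case let $\tau_P$ be the largest multiple of $\eps$ that is at most $y_P-\eps$. The conflict is \emph{marked} if $\cF_{c,\tau_P}(S_B)$ contains a marker whose pattern $X$ has $\ov(X,X^*)>\eps^5$. Otherwise it is \emph{unmarked}.
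\end{definition}

Let $p^{\rm mk}_{\ell,k}$ and $p^{\rm un}_{\ell,k}$ be the probabilities of a marked and of an unmarked conflict in the experiment.

\begin{lemma}\label{lem:conflict}
For all $\ell$ and $k$, $\ p^{\rm mk}_{\ell,k}+p^{\rm un}_{\ell,k}\ge\eps^2$.
\end{lemma}

\begin{proof}
Giving every $A_t$ to Alice and every $B_t$ to Bob shows that $\opt\ge2(1-\eps)$. So with probability at least $\eps$,
\[
Z:=w_A(S_A)+w_B(S_B)\ \ge\ (1+18\eps)(1-\eps)-4\eps\ \ge\ 1+11\eps .
\]
Fix such an outcome, and let $\bar x,\bar y$ be the averages of $x_P,y_P$ over $\cP$. A share is at most an $\eps$ fraction of its cell, so $w_A(S_A)\le\bar x+\eps$. Since $\bar y$ is the average of $\rate(S_B,B_t)$ over $2\le t\le R+1$,
\[
w_B(S_B)\le\eps+\frac1R\sum_{t=1}^R\rate(S_B,B_t)\le\bar y+2\eps .
\]
Hence $\bar x+\bar y\ge1+8\eps$. As $x_P+y_P\le2$, at least an $\eps$ fraction of the cells have $x_P+y_P\ge1+7\eps$. Finally, $S_A$ and $S_B$ are disjoint, so $\gap_{X^*}(S_B)\ge w_B(S_B)-(1-\bar x)\ge Z-1-\eps\ge3\eps$.
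\end{proof}

\subsection{Unmarked Conflicts Raise Bob's Utility}

This step uses only truthfulness.

\begin{proposition}\label{prop:bob}
For $\ell,k\le L$, $\ \bar u_B(\ell,k+1)-\bar u_B(\ell,k)\ge\frac12\eps^{10}\,p^{\rm un}_{\ell,k}-4\eps^{15}$.
\end{proposition}

\begin{proof}
Draw $(a,b)$ from $\cD_{\ell,k}$. Add one fresh marker to every pattern, and call the resulting valuation $b^+$. Let $F^*$ be the new marker of the true pattern. Define a random involution $\pi$ of $M$ as follows. In each of Alice's cells $c\cup D$ with $|F^*\cap c|\le|D|$, swap the items of $F^*\cap c$ with uniformly random distinct items of $D$. Leave all other items fixed. Let
\[
\hat b(S)=b^+(\pi S).
\]
We will let a bidder with valuation $\hat b$ report $b$.

\emph{Step 1: $(a,\hat b)$ has distribution $\cD_{\ell,k+1}$.} Condition on $\cP$, and let $\Gamma$ be the group of permutations of $M$ that map each of Alice's cells to itself. Let $\beta$ be the data defining $b^+$, namely $\cQ$ and the markers of each pattern. Then $\pi\in\Gamma$, and $\hat b$ is the valuation defined by $\pi\beta$. The law of $\beta$ is $\Gamma$-invariant. The rule for drawing $\pi$ from $\beta$ does not refer to the names of items, so the law of $\pi\beta$ is also $\Gamma$-invariant. An invariant law is determined by the probabilities of the orbits, and $\pi\beta$ is always in the orbit of $\beta$. So the two laws agree. Alice's probes are independent of all this, which proves the claim.

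Let $S_B$ be Bob's bundle on input $(a,b)$. By Step 1 and~\eqref{eq:ic},
\begin{equation}\label{eq:bobic}
\bar u_B(\ell,k+1)-\bar u_B(\ell,k)\ge\E\big[b^+(\pi S_B)-b(S_B)\big]-2\xi .
\end{equation}
From now on, condition on the sample $(a,b)$ and the outcome. These carry no information about $F^*$ or the choice of swaps.

\emph{Step 2: the swap costs little.} Let $V$ be the set of items moved by $\pi$, so that $S_B\triangle\pi S_B\subseteq V$. An item of a contested cell is in $V$ with probability at most $\rho$. An item of a share is in $V$ with probability at most $\rho|c|/|D|\le2\eps^{15}$. No other item moves. Evaluate $b^+$ at $\pi S_B$ using the old families $\cF_{c,\tau}(S_B)$. By~\eqref{eq:lip}, the loss relative to $b(S_B)$ is at most $w_B(V)+\eps^8\mu^{S_B}(V)$. Its expectation is at most $3\eps^{15}$.

\emph{Step 3: each unmarked conflict gives a gain.} Suppose there is an unmarked conflict at $P=c\cup D$. Then $\cF_{c,\tau_P}(S_B)\cup\{F^*\}$ is spread. We claim that $\score_{c,\tau_P}(F^*,\pi S_B)=1$ with probability at least $1/2$.

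By Markov's inequality, $w_B(V)\le\eps^2$ except with probability $2\eps^{13}$. In that case $\gap_{X^*}(\pi S_B)\ge3\eps-\eps=2\eps$. Next, $\rho|c|/2\le|F^*\cap c|\le|D|$ except with probability $\exp(-\Omega(\rho^2s))$. In that case $\rate(\pi S_B,F^*\cap c)$ is the fraction of a uniformly random subset of $D$, of size $|F^*\cap c|$, that lies in $S_B$. By Hoeffding's inequality, this fraction is at least $y_P-\eps\ge\tau_P$ except with probability $\exp(-\eps^2\rho s)$. The claim follows.

Distinct cells $P$ give distinct pairs $(c,\tau_P)$, and each pair has weight $\eps^8/(R^2d)=\eps^{10}/d$ in $b^+$. Alice has $d$ cells. So, averaging over the sample and the outcome, adding $F^*$ to these families gains at least $\frac12\eps^{10}p^{\rm un}_{\ell,k}$. Substituting this gain and the loss of Step 2 into~\eqref{eq:bobic} completes the proof.
\end{proof}

\subsection{Marked Conflicts Raise Alice's Utility}

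We first show that a marked conflict leaves a hole in Alice's bundle.

\begin{lemma}\label{lem:hole}
Suppose the sample is regular and there is a conflict at $P=c\cup D$. Then every $F\in\cF_{c,\tau_P}(S_B)$ has $\deficit_P(F,S_A)\ge2\eps$.
\end{lemma}

\begin{proof}
The score of $F$ is positive, so $\rate(S_B,F\cap c)>\tau_P-\eps>y_P-3\eps$. Since the bundles are disjoint, $\rate(S_A,F\cap c)\le1-y_P+3\eps\le x_P-4\eps$. By regularity and $|D|\le\eps|c|$,
\[
|P|\cdot\deficit_P(F,S_A)\ \ge\ |c|\big(x_P-(x_P-4\eps)(1+\eps)-\eps(1+\eps)\big)\ \ge\ |c|(2\eps+3\eps^2).
\]
Now use $|P|\le(1+\eps)|c|$.
\end{proof}

Next we describe Alice's misreports. A \emph{random transposition} of a zone picks two of Bob's cells in that zone, uniformly and independently, and exchanges them. A \emph{shuffle} applies $\eps^{42}d$ independent random transpositions in each zone. It acts on items through the order-preserving bijections between cells, and it fixes $B_{R+1}$. A shuffle maps $\cQ$ to itself and patterns to patterns, and its inverse is again distributed as a shuffle.

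\begin{lemma}\label{lem:shuffle}
Let $\sigma$ be the product of two independent shuffles. If $\ov(X,Y)>\eps^5$, then
\[
\Pr[\ov(X,\sigma Y)\ge\ov(X,Y)]\le\exp(-\eps^{51}d/4).
\]
\end{lemma}

\begin{proof}
Put $\eta=\eps^{42}$. In expectation, a random transposition multiplies the part of $\one_Y-\eps$ in its zone by $1-2/d$. Hence
\[
\E[\ov(X,\sigma Y)]=(1-2/d)^{2\eta d}\ov(X,Y)\le\ov(X,Y)-2\eta\eps^5 .
\]
There are $2\eta Rd$ transpositions, and changing one of them changes the overlap by at most $4/(Rd)$. McDiarmid's inequality bounds the probability by $\exp(-\eta\eps^{10}Rd/4)$.
\end{proof}

\begin{proposition}\label{prop:alice}
If the mechanism's communication is less than $\exp(\eps^{53}d)$, then for $\ell,k\le L$,
\[
\bar u_A(\ell+1,k)-\bar u_A(\ell,k)\ge\eps^{37}\,p^{\rm mk}_{\ell,k}-5\eps^{41}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a reduction from \textsc{Disjointness}.} Let $N=\lceil\exp(\eps^{52}d)\rceil$. Alice and Bob hold $I,J\subseteq[N]$ with $|I\cap J|\le1$. They publicly draw a layout $(\cQ,\cP^0)$, with true pattern $X^0$, and independent shuffles $\pi_1,\dots,\pi_N$. A pattern $X$ is \emph{assigned to $i$} if
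\[
\ov(X,\pi_iX^0)>\ov(X,\pi_jX^0)\quad\text{for all }j\ne i .
\]
Each pattern is assigned to at most one index.

Bob needs a marker for each pair $(X,r)$, where $X$ is a pattern and $r\le k$. There are at most $L2^{Rd}$ such pairs, so each can be given its own slot in Alice's batch number $\ell+1$. For each pair, the players publicly draw a random set $F_{X,r}$.
\begin{itemize}[itemsep=0pt]
\item If $X$ is assigned to some $i\in J$, Bob uses $F_{X,r}$ as his marker $(X,r)$.
\item If $X$ is assigned to some $i\in I$, Alice uses $\pi_i^{-1}F_{X,r}$ as her probe in slot $(X,r)$.
\end{itemize}
All other markers and probes are fresh random sets. This defines $a$ at level $\ell+1$ and $b$ at level $k$, with no communication.

If $I\cap J=\emptyset$, no set is used by both players, so $(a,b)\sim\cD_{\ell+1,k}$. If $I\cap J=\{i\}$, the players share exactly the sets whose patterns are assigned to $i$. The shuffles are exchangeable, so the law of $(a,b)$ is then the same for all such $I,J$. Call it $\cD^*$.

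\emph{Step 2: the two cases give Alice nearly the same utility.} The players run the mechanism as in Lemma~\ref{lem:sample}, with $K=R^{50}$, and Alice announces a bit that equals $1$ with probability $a(S_A)/2$. Twice the mean of this bit is within $4\eps^{50}$ of the expectation of $u_A$. Suppose that the expectations of $u_A$ under $\cD_{\ell+1,k}$ and $\cD^*$ differ by more than $\eps^{45}$. Then $O(\eps^{-90})$ independent repetitions decide whether $I\cap J=\emptyset$ with error at most $1/6$. Aborting at six times the bound on the expected communication gives a protocol with error at most $1/3$ that uses $O(\eps^{-90}\exp(\eps^{53}d))$ bits. Since $\eps^{52}d\ge R^8$, this contradicts Theorem~\ref{thm:disj} for large $R$. Therefore
\begin{equation}\label{eq:indist}
\bar u_A(\ell+1,k)\ge\E_{\cD^*}[u_A]-\eps^{45}.
\end{equation}

\emph{Step 3: a misreport under $\cD^*$.} Assume $I\cap J=\{1\}$. Let $a^+$ be obtained from $a$ by applying $\pi_1$ to all its cells and probes, so that $a(S)=a^+(\pi_1S)$. Let $a'$ be $a^+$ without its last batch. We let Alice report $a'$.

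The valuation $a'$ has cells $\cP=\pi_1\cP^0$, and the layout $(\cQ,\cP)$ has true pattern $X^*=\pi_1X^0$. Given $\cQ$, the law of $\cP^0$ is invariant under every permutation that preserves $\cQ$. Given the layout and the shuffles, the probes of $a'$ and the markers of $b$ are independent random sets. Hence $(a',b)\sim\cD_{\ell,k}$, and, given $\cQ$, this sample is independent of $(\pi_1,\dots,\pi_N)$.

Let $(S_A,S_B)$ be the outcome on $(a',b)$. The shuffle $\pi_1$ moves at most $2\eps^{42}Rd$ of Bob's cells. Each has weight at most $1/d$ under the additive part of $a^+$, because any of Alice's cells that meets it is at least as large as it is. By Lemma~\ref{lem:alice}, $a(S_A)\ge a^+(S_A)-4\eps^{41}$. So~\eqref{eq:ic} gives
\begin{equation}\label{eq:aliceic}
\E_{\cD^*}[u_A]\ge\bar u_A(\ell,k)+\E\big[a^+(S_A)-a'(S_A)\big]-4\eps^{41}-2\xi .
\end{equation}

\emph{Step 4: each marked conflict gives a gain.} Adding probes never lowers any $g_P$. Suppose that $(a',b)$ is regular and there is a marked conflict at $P$. Choose a witnessing marker $F$, with pattern $X$, by a fixed rule that depends only on this sample and the outcome. Since $X^0=\pi_1^{-1}X^*$, the pattern $X$ is assigned to $1$ exactly when
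\[
\ov(X,X^*)>\ov(X,\pi_j\pi_1^{-1}X^*)\quad\text{for all }j\ne1 .
\]
Given $\cQ$, the pair $(X,X^*)$ is independent of the shuffles, and $\ov(X,X^*)>\eps^5$. By Lemma~\ref{lem:shuffle} and a union bound, $X$ is assigned to $1$ except with probability $N\exp(-\eps^{51}d/4)\le\eps^{50}$.

If $X$ is assigned to $1$, then $\pi_1^{-1}F$ is in the last batch of $a$, so $F$ is in the last batch of $a^+$. By Lemma~\ref{lem:hole}, $F$ contributes the value $1$ at $P$. By regularity, fewer than $\eps^{-19}$ probes of $a'$ contribute a positive value at $P$. So $g_P(S_A)$ is larger by at least $1$ for $a^+$ than for $a'$. Averaging over $P$,
\[
\E\big[a^+(S_A)-a'(S_A)\big]\ge\eps^{37}\big(p^{\rm mk}_{\ell,k}-e^{-d}-\eps^{50}\big).
\]
Together with~\eqref{eq:indist} and~\eqref{eq:aliceic}, this proves the proposition.
\end{proof}

\subsection{Wrapping Everything Up}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
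Suppose that the communication is less than $\exp(\eps^{53}d)$. Average Propositions~\ref{prop:bob} and~\ref{prop:alice} over $(\ell,k)\in[L]^2$. The left side of the first telescopes in $k$, and that of the second telescopes in $\ell$. Each average is therefore at most $3/L=3\eps^{41}$. It follows that the average of $p^{\rm un}_{\ell,k}$ is at most $10\eps^5$, and the average of $p^{\rm mk}_{\ell,k}$ is at most $8\eps^4$. Their sum is less than $\eps^2$, contradicting Lemma~\ref{lem:conflict}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Welfare never exceeds $\opt$. So a $(1/2+10/R)$-approximation obtains $(1/2+9/R)\opt$ with probability at least $1/R$, and Theorem~\ref{thm:lower} applies to it. For the first claim, fix a large $R\ge10/\eps$ and take the largest permitted $d$, which is $\Theta(\sqrt m)$. For the second, take $R=\lfloor\log m/(20\log\log m)\rfloor$, so that $R^{2R}\le m^{1/10}$. Let $d$ be the largest multiple of $R^{60}$ below $m^{2/5}$. For large $m$ we have $2d^2R^{100+2R}\le m$ and $d/R^{53}\ge m^{1/3}$.
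\end{proof}

\section{Matching the Lower-Order Term}\label{sec:upper}

By Section~\ref{sec:lower}, one bidder's report can say little about what the other is offered if the first is to receive the leftovers. In our mechanism it determines a single coarsely rounded number.

\subsection{The Mechanism}

Let $\lambda=\lceil4\ln m\rceil$ and $K=e^\lambda$. A bidder who \emph{picks at base price $q$} submits a list of $\lambda^2$ bundles and receives a uniformly random entry of the list. If item $j$ appears in $k_j$ entries, the bidder pays
\[
\frac1{\lambda^2}\sum_j\ \sum_{k=0}^{k_j-1}q\,e^{k/\lambda}.
\]

Draw $\theta$ uniformly from $[0,1)$. The \emph{scale} of a valuation $v$ is the largest number of the form $K^{i+\theta}$, with $i\in\mathbb{Z}$, that is at most $v(M)$. It is $0$ if $v(M)=0$.

\paragraph{The priced auction.} A fair coin makes one bidder the \emph{picker} and the other the \emph{receiver}. They simultaneously announce their scales $q_P$ and $q_R$. The picker submits a list that maximizes his expected utility at base price $\min\{q_P,q_R\}$. The auctioneer draws an entry $S$.
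\begin{itemize}[itemsep=0pt]
\item If $q_P\ge q_R$, the picker receives $S$ and pays for his list. Otherwise he receives and pays nothing.
\item If $q_R\ge q_P$, the receiver may buy $M\setminus S$ for the fee $q_P$. Otherwise she receives and pays nothing.
\end{itemize}
The full mechanism runs the priced auction with probability $1/10$. Otherwise it sells the grand bundle by a second-price auction.

\begin{theorem}\label{thm:upper}
This mechanism is truthful in expectation and uses $\poly(m)$ communication. For two XOS bidders it is a $\big(\frac12+\Omega(\frac{\log\log m}{\log m})\big)$-approximation.
\end{theorem}

\subsection{Analysis}

\begin{lemma}\label{lem:pick}
Suppose that a bidder with valuation $v$ picks optimally at base price $q$. Let $y_j=k_j/\lambda^2$ and $p_j=qK^{y_j}$. For every nonnegative additive function $\omega\le v$,
\[
\E[v(S)]\ge e^{-1/\lambda}\sum_j\big(p_jy_j+(\omega_j-p_j)^+\big).
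\]
\end{lemma}

\begin{proof}
Let $T=\{j:\omega_j>p_j\}$. Emptying an entry $S$ of the list saves $e^{-1/\lambda}p(S)/\lambda^2$. Putting $T$ in its place costs at most $p(T)/\lambda^2$. By optimality,
\[
v(S)-e^{-1/\lambda}p(S)\ge v(T)-p(T)\ge\sum_j(\omega_j-p_j)^+ .
\]
Average over the entries $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The communication bound is immediate.

\emph{Truthfulness.} Whatever the picker does, he either gets nothing or picks some list at base price $q_R$. Following the protocol gives him the best of these options. Indeed, if $q_P<q_R$ then his value for $M$ is below $q_R$, so the list of empty bundles is optimal. Whatever the receiver does, she either gets nothing or gets the offer $M\setminus S$ for the fee $q_P$, where $S$ is drawn from the picker's list at base price $q_P$. Following the protocol forgoes this offer only if $q_R<q_P$, and then the fee exceeds her value for $M$.

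\emph{Welfare.} Let $V=\max\{a(M),b(M)\}$, so that $V\le\opt\le2V$. If the smaller of $a(M),b(M)$ is at most $V/2$, the grand-bundle auction alone contributes $\frac9{10}\cdot\frac23\opt=0.6\,\opt$. Assume otherwise. The grand-bundle auction obtains at least $\opt/2$, so it suffices to prove the bound for the priced auction.

Fix an optimal partition of $M$, and for each bidder an additive function in her XOS representation that attains her value on her part. Let $\omega_j$ be the weight of item $j$ for its owner, so that $\sum_j\omega_j=\opt$. Condition on $\theta$, and suppose that both scales equal $q$. Let $y_j,p_j$ be the quantities of Lemma~\ref{lem:pick} when the owner of $j$ picks, and let $y'_j,p'_j$ be those when the other bidder picks. A receiver who declines the offer forgoes a value of at most $q$. By Lemma~\ref{lem:pick}, the expected welfare over the two assignments of roles is at least
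\begin{equation}\label{eq:welfare}
\frac{e^{-1/\lambda}}2\sum_j\Big(\underbrace{p_jy_j+(\omega_j-p_j)^+}_{\alpha_j}+\underbrace{p'_jy'_j+\omega_j(1-y'_j)}_{\beta_j}\Big)-q .
\end{equation}

Fix an item and drop the index $j$. Let $z=\max\{0,\log_K(\omega/q)\}$, which is less than $1$ because $\omega\le V<qK$.

If $y\ge z$, then $p\ge\omega$ and $\alpha\ge\omega z$. If $y=z-t$ with $t>0$, then $p=\omega K^{-t}$ and
\[
\alpha=\omega\big(1-K^{-t}(1-z+t)\big)\ge\omega(z-tK^{-t})\ge\omega(z-1/\lambda).
\]

If $y'\ge z$, then $p'\ge\omega$ and $\beta\ge\omega$. If $y'=z-t$ with $t>0$, then
\[
\beta=\omega\big(1-z+t+K^{-t}(z-t)\big).
\]
In both cases $\beta\ge\omega(1-z)$. Now let $\Delta=(\ln\lambda)/(2\lambda)$. If $z\ge1/4$ and $m$ is large, then in fact $\beta\ge\omega(1-z+\Delta)$. This is clear if $y'\ge z$ or $t\ge\Delta$. Otherwise $K^{-t}(z-t)\ge\lambda^{-1/2}/8\ge\Delta$.

So~\eqref{eq:welfare} is at least
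\[
\frac{e^{-1/\lambda}}2\Big((1-1/\lambda)\,\opt+\Delta\sum_{j:\,z_j\ge1/4}\omega_j\Big)-q .
\]

It remains to average over $\theta$. The larger scale is $q=VK^{-u}$ with $u$ uniform in $[0,1)$, so $\E[q]\le V/\lambda$. The scales differ only if $q>V/2$, which has probability at most $1/\lambda$. With probability $1/4$ we have $u\ge3/4$. Then the scales agree, and since $K\ge m^4$, every item with $\omega_j\ge V/(2m)$ has $z_j\ge1/4$. These items carry at least half of $\opt$. The expected welfare of the priced auction is therefore at least
\[
\Big(\frac12+\frac{\Delta}{16}-O\Big(\frac1\lambda\Big)\Big)\opt=\Big(\frac12+\Omega\Big(\frac{\log\log m}{\log m}\Big)\Big)\opt. \qedhere
\]
\end{proof}

\appendix
\section{Missing Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Let $u_j=u_A(\frac jKa,b)$, and let $f_j\in[0,2]$ be the expectation of $a(S_A)$ on input $(\frac jKa,b)$. Applying~\eqref{eq:ic} in both directions gives
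\[
f_{j-1}/K-2\xi\le u_j-u_{j-1}\le f_j/K+2\xi .
\]
Sum over $j=1,\dots,K$, and use $u_0=0$ and $|f_K-f_0|\le2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:xos}]
Fix a nonempty $S$, and increase $\mu$ on $S$ until $\mu(S)=v(S)$. The hypothesis still holds, so $v(T)\ge\mu(T)$ for all $T\subseteq S$. Extend $\mu$ by zero outside $S$. By monotonicity, $v(T)\ge v(T\cap S)\ge\mu(T)$ for every $T$. So $v$ is the maximum of these additive functions over all $S$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:regular}]
For a probe $G$, let $\tilde G=1-\one_G/\rho$. For each $P\in\cP$, use the inner product that averages over the items of $P$. Then $\deficit_P(G,S)=\langle\one_S,\tilde G\rangle$. We have $\E\|\tilde G\|^2\le1/\rho$, and $\E\langle\tilde G,\tilde G'\rangle=0$ for distinct probes.

Consider the inequalities in (i), together with $\|\tilde G\|^2\le2/\rho$ and $\langle\tilde G,\tilde G'\rangle\le\eps^2/2$ for every cell and all distinct probes. All cells and shares have at least $s$ items. By Hoeffding's inequality, each of these inequalities fails with probability at most $\exp(-\Omega(\eps^4\rho^4s))=\exp(-\Omega(R^{32}d))$. There are $\exp(O(Rd))$ of them, so all hold with probability at least $1-e^{-d}$.

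Suppose they hold, and that $r$ probes have deficit above $\eps$ for some $P$ and $S$. By Cauchy--Schwarz, $r^2\eps^2\le\|\sum\tilde G\|^2\le2r/\rho+r^2\eps^2/2$. Hence $r\le4\eps^{-18}<\eps^{-19}$.
\end{proof}

\end{document}
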